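\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,vmargin={3cm,3cm},hmargin={2.3cm,2.3cm}]{geometry}
\usepackage[colorlinks=true]{hyperref}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ai}{\mathrm{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title{\textsc{The critical window of parking on the binary tree\\ and the third Painlev\'e equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cars arrive in i.i.d.\ numbers on the vertices of the infinite binary tree and drive towards the root until they find a free spot. Aldous, Contat, Curien and H\'enard located the threshold of this process. They asked about its near-critical behaviour and about a precise link with the Derrida--Retaux model. We determine the scaling limit of the whole critical window for generic arrival laws. At distance $\varepsilon$ from the threshold the process evolves over $\varepsilon^{-3/4}$ generations, and on this scale it is described by one solution of the third Painlev\'e equation, which does not depend on the arrival law. Above the threshold, the growth rate of the flux is $\exp(-(K+o(1))\varepsilon^{-3/4})$, where $K$ is given by the second zero of that solution. We also show that a change of variable by first passage times maps parking with extra cars on the boundary exactly onto the Derrida--Retaux model.
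\end{abstract}

\section{Introduction}

Parking was introduced on the line by Konheim \& Weiss \cite{KW} and on rooted trees by Lackner \& Panholzer \cite{LP}. It has a phase transition on critical Galton--Watson trees \cite{GP,CH} and on supercritical ones \cite{GP,BBJ}. Aldous, Contat, Curien \& H\'enard \cite{ACCH} found the threshold on the infinite binary tree by enumerating fully parked trees. Chen \& Contat \cite{CC} then treated geometric Galton--Watson trees, and Contat \& Curien \cite{CoCu} obtained scaling limits of fully parked trees.

The enumerative approach describes the final configuration, and it stops at the threshold, beyond which every vertex is occupied. It does not say how the traffic jam forms. In the related model of Derrida \& Retaux \cite{DR}, the analogous question leads to their conjecture that the free energy behaves like $\exp(-(K+o(1))\varepsilon^{-1/2})$. The exponent $1/2$ was proved in \cite{CDDHLS}, and solvable variants were treated in \cite{HMP,AHM}. Near-critical exponents for parking, and a firm connection between the two models, are among the problems listed in \cite[Section 6]{ACCH}. In this paper we give the connection and compute the near-critical scaling limit exactly.

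\paragraph{Parking one generation at a time.} Each vertex of the rooted binary tree has one parking spot and receives an independent number of cars, distributed as a random variable $A$ with law $\mu$ and generating function $G$. We assume $\mu(\{0,1\})<1$. Let $Z_n$ be the number of cars that leave through the root when we only keep the cars arriving at heights less than $n$. Then $Z_0=0$ and
\begin{equation}\label{eq:rde}
Z_{n+1}\overset{(d)}{=}\big(Z_n^{(1)}+Z_n^{(2)}+A-1\big)_+ ,
\end{equation}
with independent variables on the right. We study
$$q_n=\P\big(Z_n^{(1)}+Z_n^{(2)}+A=0\big)\qquad\text{and}\qquad \mathcal F(\mu)=\lim_{n\to\infty}2^{-n}\E[Z_n].$$
If the cars move at unit speed, $q_n$ is the probability that the root is still free at time $n$. The law $\mu$ is \textbf{subcritical} if the increasing limit $Z$ of $Z_n$ is finite, in which case it has finite mean. The growth rate $\mathcal F(\mu)$ is positive exactly when $\mu$ is \textbf{supercritical}, see \cite{BBJ}. Put
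$$\phi(y)=\frac{(y-1)G(y)}{y^2},\qquad J(y)=y^3\phi'(y)=y(y-1)G'(y)-(y-2)G(y).$$
We have $J(1)=1$ and $J''(y)=3yG''(y)+y(y-1)G'''(y)>0$ for $y\geq1$. We call $\mu$ \textbf{generic critical} if there are $1<\rho<\bar\rho$ such that
$$G(\bar\rho)<\infty\qquad\text{and}\qquad J(\rho)=J'(\rho)=0 .$$
This is the critical case of \cite[Theorem 1]{ACCH} in what is called there the generic situation, and $\rho$ is their $t_c$. It includes all critical laws with bounded support, and the critical Poisson and geometric laws. We set
$$p_\circ=\frac1{4\phi(\rho)},\qquad \sigma=\Big(\frac{p_\circ J''(\rho)}{6\rho^3}\Big)^{1/3}.$$
By \cite[Theorem 2]{ACCH}, $p_\circ$ is the probability that the root stays free forever.

\paragraph{The critical window.} For $\kappa\in\mathbb R$ consider the system
\begin{equation}\label{eq:P3}
tg'=g-2g^2v-\tfrac23\kappa t,\qquad tv'=-v+2gv^2+\tfrac23\kappa t^2g,
\end{equation}
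with the initial condition
\begin{equation}\label{eq:init}
t^{1/3}g(t)\to\gamma:=2^{1/3}\,\frac{\Gamma(2/3)}{\Gamma(1/3)}\qquad\text{and}\qquad g(t)v(t)\to\frac23\qquad\text{as }t\downarrow0 .
\end{equation}
It has a unique maximal solution $(g_\kappa,v_\kappa)$, defined on an interval $(0,T_\kappa)$, see Lemma~\ref{lem:ode}. Eliminating $v$ gives the third Painlev\'e equation
\begin{equation}\label{eq:P3bis}
g''=\frac{(g')^2}{g}-\frac{g'}{t}-\frac{4\kappa}{3}\,g^3-\frac{4\kappa^2}{9g}.
\end{equation}
For $\kappa>0$, the time $T_\kappa$ is the second positive zero of $g_\kappa$. For $\kappa\leq0$ it is infinite. Our scaling function is
\begin{equation}\label{eq:u}
u_\kappa(t)=\frac{1-4(1-g_\kappa v_\kappa)^2}{4t^2}+\frac{2\kappa v_\kappa}{3t}-\frac{\kappa g_\kappa^2}{3}.
\end{equation}

\begin{theorem}[Scaling limit of the critical window]\label{thm:window}
Let $\mu$ be generic critical and $\kappa\in\mathbb R$. Let $N\to\infty$ along a sequence of positive reals, and let $\mu^N$ be laws whose functions $G^N,\phi^N,J^N$ satisfy
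\begin{equation}\label{eq:window}
\sup_{|y|\leq\bar\rho}|G^N(y)-G(y)|=O(N^{-4/3})\qquad\text{and}\qquad \frac{p_\circ}{\sigma\rho^3}\,N^{4/3}J^N(\rho)\to\kappa .
\end{equation}
Then, for parking with arrival law $\mu^N$, locally uniformly in $t\in(0,T_\kappa)$,
$$N^2\Big(\phi^N(\rho)\,q_{\lfloor Nt\rfloor}-\frac14\Big)\longrightarrow u_\kappa(t).$$
Moreover, for $s\in\mathbb C$ let $\psi(\cdot,s)$ be the solution of $\partial_t^2\psi=-(s^3+\kappa s+u_\kappa)\psi$ such that $\psi=t^{1/6}\big(1+\frac32\gamma st^{2/3}+O(t^{4/3})\big)$ as $t\downarrow0$. If $t<T_\kappa$ and $\psi(\cdot,s)$ has no zero in $(0,t]$, then
$$N\Big(\E\Big[\Big(\rho+\frac{s}{\sigma N^{2/3}}\Big)^{Z_{\lfloor Nt\rfloor}+A-1}\Big]-\frac12\Big)\longrightarrow-\frac{\partial_t\psi(t,s)}{\psi(t,s)} .$$
\end{theorem}

The arrival law enters the limit only through the number $\kappa$, and by scaling only the sign of $\kappa$ matters. The three cases are as follows.
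\begin{itemize}
\item For $\kappa<0$, the function $g_\kappa$ is, up to a change of variables, a solution of the radial sinh-Gordon equation known from the two-dimensional Ising model \cite{MTW}, see Section~\ref{sec:comments}.
\item For $\kappa=0$ everything is explicit: $u_0(t)=5/(36t^2)$ and $\psi(t,s)=t^{1/6}\Ai(-(3t/2)^{2/3}s)/\Ai(0)$.
\item For $\kappa>0$ we have $u_\kappa(t)\sim-2(T_\kappa-t)^{-2}$ as $t\uparrow T_\kappa$. This explosion is the formation of the jam.
\end{itemize}

\paragraph{An exact link with the Derrida--Retaux model.} The Derrida--Retaux model is the recursion
$$D_{n+1}\overset{(d)}{=}\big(D_n^{(1)}+D_n^{(2)}-1\big)_+ ,$$
started from a random non-negative integer $D_0$. It is \eqref{eq:rde} with cars on the boundary only. It turns out that cars arriving inside the tree can be removed by a change of variable. Let $\mu$ be any subcritical law and write $p_\circ=\lim q_n$. Let $\tau(k)$ be the hitting time of $-k$ by a random walk with steps distributed as $Z+A-1$, where $Z$ and $A$ are independent. This is the walk followed by the flux along a branch as long as it meets no free spot, as in \cite{GP,CH}.

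\begin{theorem}[Parking is conjugate to Derrida--Retaux]\label{thm:DR}
Let $\mu$ be subcritical and let $B$ be a random non-negative integer. Let $(\widetilde Z_n)$ follow \eqref{eq:rde} from $\widetilde Z_0=Z+B$, and let $(D_n)$ be the Derrida--Retaux model started from $D_0=\tau(B)$. Then for every $n\geq0$,
$$\tau(\widetilde Z_n)\overset{(d)}{=}\tau(Z)+D_n ,$$
where in each expression all the ingredients are independent. In particular
$$\P(\widetilde Z_n=0)=\P(Z=0)\,\P(D_n=0)\qquad\text{and}\qquad \E[\widetilde Z_n]=\E[Z]+p_\circ\E[D_n].$$
\end{theorem}

Results on the Derrida--Retaux free energy therefore transfer to parking with extra cars on the boundary. For instance, by the criterion of Collet, Eckmann, Glaser \& Martin \cite{CEGM}, $\lim 2^{-n}\E[\widetilde Z_n]$ is positive if and only if $\E[(D_0-1)2^{D_0}]\in(0,\infty]$. At a generic critical point this holds for every $B$ that is not almost surely zero, see Section~\ref{sec:DR}.

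\paragraph{The supercritical flux.} Combining Theorem~\ref{thm:window} with the change of variable behind Theorem~\ref{thm:DR}, we obtain the analogue of the Derrida--Retaux conjecture for parking, including the constant.

\begin{theorem}[Growth rate near the threshold]\label{thm:free}
Let $(\mu_\alpha)$ be a stochastically increasing family of laws with mean $\alpha$. Suppose that $\mu_{\alpha_c}$ is generic critical and that $\alpha\mapsto G_\alpha$ is differentiable at $\alpha_c$ for the uniform norm on $\{|y|\leq\bar\rho\}$. Put $\Lambda=\frac{p_\circ}{\sigma\rho^3}\,\partial_\alpha J_\alpha(\rho)|_{\alpha=\alpha_c}$. Then $\Lambda>0$ and
$$\mathcal F(\mu_\alpha)=\exp\Big(-\frac{T_1\log2+o(1)}{\big(\Lambda(\alpha-\alpha_c)\big)^{3/4}}\Big)\qquad\text{as }\alpha\downarrow\alpha_c .$$
\end{theorem}

A rough numerical integration, not used in the proofs, gives $T_1\approx4.9$. Here are the constants for three families of \cite{ACCH}.
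\begin{itemize}
\item \textit{Binary$_{\,0/2}$ arrivals:} $\alpha_c=\frac1{14}$ and $\Lambda=\frac{49}{108}\,288^{1/3}$.
\item \textit{Poisson arrivals:} $\alpha_c=3-2\sqrt2$ and $\Lambda=\frac14(2+\sqrt2)(6+6\sqrt2)^{1/3}$.
\item \textit{Geometric arrivals:} $\alpha_c=\frac18$ and $\Lambda=\frac83$.
\end{itemize}

\paragraph{From a cubic to Painlev\'e III.} We do not enumerate trees. The function $W_n(y)=\E[y^{Z_n+A-1}]$ satisfies $W_{n+1}=W_n^2+q_n\phi$, and criticality means that $\phi$ has a horizontal inflection point at $\rho$. Near this point the recursion is an Euler scheme for the Riccati equation
$$\partial_th=h^2+s^3+\kappa s+u(t),$$
in which $u$ is unknown. Balancing its terms gives the exponent $3/4$. Chen, Dagard, Derrida \& Shi \cite{CDDS} used a Riccati equation and its linearisation to find self-similar solutions of the continuous Derrida--Retaux equation. The idea of recovering a potential from a family of Riccati solutions comes from inverse spectral theory, see Simon \cite{Simon}.

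We first prove tightness, using that $Z_n$ increases with $n$ (Section~\ref{sec:riccati}). Any limit is of the form $h=-\partial_t\psi/\psi$, where $\psi$ solves a Schr\"odinger equation at energy $\lambda=s^3+\kappa s$, with a boundary condition that is affine in $s$. Positivity of probabilities forces $\psi$ to decay as $s\to-\infty$. Since $s$ is an algebraic function of $\lambda$, Liouville's theorem then yields a closed equation, as in the theory of isomonodromic deformations \cite{FIKN}. This is done in Section~\ref{sec:solve}. For Theorem~\ref{thm:free} we must also show that the discrete system jams within $o(N)$ steps of the explosion of its limit, a step that is heuristic in \cite{DR,CDDS}. We prove it in Section~\ref{sec:free}.

\section{Background}

\subsection{A quadratic recursion}
Let $H_n(y)=\E[y^{Z_n}]$. For any initial law, \eqref{eq:rde} reads $H_{n+1}=H_n^2G/y+(1-1/y)q_n$, with $q_n=H_n(0)^2G(0)$. Multiplying by $G/y$ gives
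\begin{equation}\label{eq:W}
W_{n+1}=W_n^2+q_n\phi,\qquad\text{where}\quad W_n(y)=\frac{H_n(y)G(y)}{y}.
\end{equation}
Each $W_n$ is convex in $y>0$, and $W_n(1)=1$. Taking means in \eqref{eq:rde} gives
\begin{equation}\label{eq:mean}
\E[Z_{n+1}]=2\E[Z_n]+\E[A]-1+q_n .
\end{equation}
If $\E[A]\leq1$, it follows that $2^{-n}(\E[Z_n]-1)$ is non-decreasing and $2^{-n}(\E[Z_n]+1)$ is non-increasing. Hence
\begin{equation}\label{eq:Fbounds}
2^{-n}(\E[Z_n]-1)\leq\mathcal F(\mu)\leq2^{-n}(\E[Z_n]+1).
\end{equation}

Now take $Z_0=0$. Then $Z_n$ is stochastically increasing, so $q_n$ is non-increasing and
\begin{equation}\label{eq:e}
W_{n+1}-W_n=\phi\,e_n,\qquad\text{where}\quad e_n(y)=\sum_{k\geq1}\big(\P(Z_{n+1}\geq k)-\P(Z_n\geq k)\big)y^k
\end{equation}
has \textbf{non-negative coefficients}. The series $e_n$ is not zero, because with positive probability every vertex of height at most $n$ receives at least two cars. The next lemma adapts the conservation law of \cite{CEGM}.

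\begin{lemma}\label{lem:cons}
If $J(y_0)=0$ for some $y_0>1$ smaller than the radius of convergence of $G$, then $W_n'(y_0)<0$ and $W_n(y_0)<\frac12$ for all $n\geq0$.
\end{lemma}
\begin{proof}
From $J(y_0)=0$ we get $W_0'(y_0)=-G(y_0)/((y_0-1)y_0^2)<0$. Since $\phi'(y_0)=0$, \eqref{eq:W} gives $W_{n+1}'(y_0)=2W_n(y_0)W_n'(y_0)$, so these derivatives are all negative. By convexity, $|W_n'(y_0)|\leq1/(y_0-1)$. The products $\prod_{k<n}2W_k(y_0)$ are thus bounded. As $W_n(y_0)$ is strictly increasing in $n$, it never reaches $\frac12$.
\end{proof}

\subsection{The Painlev\'e transcendent}
We use one classical fact about \eqref{eq:P3bis}, the Painlev\'e property: every solution continues meromorphically along any path in $\mathbb C\setminus\{0\}$, see \cite{GLS}.

\begin{lemma}\label{lem:ode}
The problem \eqref{eq:P3}--\eqref{eq:init} has a unique maximal solution. For $c>0$ we have $u_{c^{4/3}\kappa}(t)=c^2u_\kappa(ct)$ and $T_{c^{4/3}\kappa}=T_\kappa/c$. If $\kappa>0$, then $T_\kappa$ is finite, it is the second zero of $g_\kappa$, and $u_\kappa(t)\sim-2(T_\kappa-t)^{-2}$ as $t\uparrow T_\kappa$.
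\end{lemma}
\begin{proof}
Where $g\neq0$, the first equation in \eqref{eq:P3} expresses $v$ in terms of $g$. The second one then becomes \eqref{eq:P3bis}, which we write as
\begin{equation}\label{eq:logg}
(tg'/g)'=-\tfrac43\kappa tg^2-\tfrac49\kappa^2tg^{-2}.
\end{equation}
Put $g=\gamma t^{-1/3}\mathrm e^{\ell}$. Condition \eqref{eq:init} says that $\ell\to0$ and $t\ell'\to0$. So near $0$ the problem is equivalent to
$$\ell(t)=-\int_0^t\log(t/r)\Big(\tfrac43\kappa\gamma^2r^{1/3}\mathrm e^{2\ell(r)}+\tfrac49\kappa^2\gamma^{-2}r^{5/3}\mathrm e^{-2\ell(r)}\Big)\mathrm dr,$$
which has a unique solution by contraction. The scaling relations hold because the pair $(c^{1/3}g_\kappa(ct),c^{-1/3}v_\kappa(ct))$ solves the problem with parameter $c^{4/3}\kappa$.

Let $\kappa>0$ and continue $g$ meromorphically along $(0,\infty)$. On an interval free of zeros and poles, view $L=\log|g|$ as a function of $x=\log t$. By \eqref{eq:logg} it is concave, so the interval cannot end at a pole. Suppose the interval is unbounded. For large $x$ we have $L''\leq-c$, so $L\to-\infty$, and also $L''\leq-c\,\mathrm e^{-2L}$. Multiplying the last inequality by $L'$ and integrating gives $(\mathrm e^L)'\leq-c'<0$ eventually, which is absurd. So $g$ has infinitely many zeros and no pole.

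At a zero, the equation $t(gg''-g'^2)+gg'=-t(\frac43\kappa g^4+\frac49\kappa^2)$ and its derivative give $g'=\pm\frac23\kappa$ and $tg''=g'$. Recall that $2g^2v=g-tg'-\frac23\kappa t$. At the first zero $g'=-\frac23\kappa$, so this expression vanishes together with its derivative, and $v$ is analytic there. At the second zero $g'=\frac23\kappa$, so $v\sim-\frac23\kappa t/g^2$ explodes. Inserting this in \eqref{eq:u} gives the behaviour of $u_\kappa$.
\end{proof}

\section{Reduction to a Riccati equation}\label{sec:riccati}
In this section and the next we assume \eqref{eq:window}. The symbols $\phi,W_n,q_n,e_n$ refer to $\mu^N$, and $N$ is large. The constants $c,C>0$ may change from line to line, but they do not depend on $N$ or $n$. Put
$$w_n=W_n-\tfrac12,\qquad a_n=q_n\phi(\rho)-\tfrac14,\qquad\varphi=\frac{\phi}{\phi(\rho)}-1 .$$
The sequence $a_n$ is non-increasing, $0\leq a_n+\frac14\leq C$, and \eqref{eq:W} and \eqref{eq:e} become
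\begin{equation}\label{eq:w}
w_{n+1}-w_n=w_n^2+a_n+(a_n+\tfrac14)\varphi=\phi\,e_n .
\end{equation}
For the critical law, $J$ is strictly convex with a double zero at $\rho$. Together with \eqref{eq:window}, this gives
\begin{equation}\label{eq:phi}
|\varphi(y)|\leq C\big(|y-\rho|^3+N^{-4/3}|y-\rho|\big),\qquad -\varphi(\rho-x)\geq cx^3-CN^{-4/3}x,
\end{equation}
for $y$ in a complex neighbourhood of $[1,\rho]$ and for $x\in[0,\rho-1]$. The constants in \eqref{eq:window} were chosen so that, locally uniformly in $s\in\mathbb C$,
\begin{equation}\label{eq:lambda}
\tfrac14N^2\varphi(y_N(s))\to\lambda(s):=s^3+\kappa s,\qquad\text{where}\quad y_N(s)=\rho+\frac{s}{\sigma N^{2/3}} .
\end{equation}
Until the end of Section~\ref{sec:solve} we also assume that
\begin{equation}\label{eq:H}
w_n(\rho)\leq0\quad\text{for all }n\leq N. \tag{H}
\end{equation}
This assumption will be removed in Section~\ref{sec:thm1}.

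\subsection{A priori estimates}
Let $\Pi_n=\prod_{k<n}2W_k(\rho)$. The main point is to find its order of magnitude.

\begin{proposition}[Tightness]\label{prop:apriori}
There are $\theta,c,C>0$ such that, for $1\leq n\leq\theta N$:
\begin{enumerate}
\item[(i)] $|w_n(\rho)|\leq C/n$ and $|a_n|\leq C/n^2$;
\item[(ii)] $w_n'<0$ on $[1,\rho]$, and $w_n>0$ on $[1,\rho-Cn^{-2/3}]$;
\item[(iii)] $c\leq n^{1/3}\Pi_n\leq C$;
\item[(iv)] for complex $y$ with $|y-\rho|\leq cn^{-2/3}$,
$$w_n(y)-w_n(\rho)=W_0'(\rho)\,\Pi_n\,(y-\rho)\Big(1+O\big(n^{2/3}|y-\rho|+(n/N)^{4/3}\big)\Big).$$
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: the point $\rho$.} Let $n\leq N$. Since $w_n(1)=\frac12$ and $w_n(\rho)\leq0$, the function $w_n$ vanishes somewhere in $(1,\rho]$. At that point the quantity \eqref{eq:w} is non-negative, and $\varphi\leq CN^{-2}$ by \eqref{eq:phi}. Hence $a_n\geq-CN^{-2}$, and in particular $a_n+\frac14\geq\frac15$.

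The sequence $b_n=-w_n(\rho)$ is non-increasing and satisfies $b_{k+1}\leq b_k-b_k^2+CN^{-2}$. If $b_n^2\geq2CN^{-2}$, then $1/b_{k+1}\geq1/b_k+\frac12$ for all $k<n$, so $b_n\leq2/n$. In either case $b_n\leq C/n$. Summing \eqref{eq:w} at $\rho$ over $\lfloor n/2\rfloor\leq k<n$ and using $a_k\geq a_n$ gives $a_n\leq C/n^2$. This proves (i) for all $n\leq N$.

\emph{Step 2: to the left of $\rho$.} Let $y=\rho-x\in[1,\rho]$ and $n\leq N/2$. If $x\geq C_0n^{-2/3}$ with $C_0$ large, then $\varphi(y)\leq-cx^3$, and \eqref{eq:w} gives $w_n(y)^2\geq-a_n-(a_n+\frac14)\varphi(y)\geq cx^3$. By continuity from $w_n(1)=\frac12$,
\begin{equation}\label{eq:lower}
w_n(\rho-x)\geq cx^{3/2}\qquad\text{for }C_0n^{-2/3}\leq x\leq\rho-1 .
\end{equation}
We claim that for all $x\in[0,\rho-1]$,
\begin{equation}\label{eq:upper}
w_n(\rho-x)\leq C_1(n^{-1}+x^{3/2}).
\end{equation}
For $k\leq N$ we have $w_k(y)\leq\frac12$ by convexity and \eqref{eq:H}, and $w_{k+1}(y)\geq w_k(y)+w_k(y)^2-C(N^{-2}+x^3)$. Suppose that \eqref{eq:upper} fails for a large $C_1$. Then for $n\leq k<2n$ we get $w_{k+1}\geq w_k+\frac12w_k^2$ at $y$, hence $1/w_{k+1}\leq1/w_k-\frac25$. This gives $0<1/w_{2n}\leq n/C_1-2n/5$, a contradiction.

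\emph{Step 3: the product $\Pi_n$.} The difference $\Delta_k(y)=w_k(y)-w_k(\rho)$ satisfies
\begin{equation}\label{eq:Delta}
\Delta_{k+1}=\big(2W_k(\rho)+\Delta_k\big)\Delta_k+(a_k+\tfrac14)\varphi .
\end{equation}
Let $x_0=\rho-1$ and $x_k=\min(C_0k^{-2/3},\rho-1)$. By (i) and \eqref{eq:upper}, $\Delta_k(\rho-x_k)\leq C/(k+1)$. By convexity,
\begin{equation}\label{eq:slope}
\Delta_k(\rho-x)\leq Cx(k+1)^{-1/3}\qquad\text{for }0\leq x\leq x_k,\ 0\leq k\leq N/2 .
\end{equation}
Fix $1\leq n\leq N/2$ and take $y=\rho-x_n$. Then $\varphi(y)\leq0$, and $\Delta_n(y)\geq c/n$ by \eqref{eq:lower}. The bracket in \eqref{eq:Delta} equals $W_k(\rho)+W_k(y)>0$. Going backwards from $n$, we see that $\Delta_k(y)>0$ for all $k\leq n$. Since $W_k(\rho)\geq W_0(\rho)\geq c$, we obtain from \eqref{eq:Delta} and \eqref{eq:slope}
$$\frac cn\leq\Delta_n(y)\leq\Delta_0(y)\,\Pi_n\exp\Big(C\sum_{k<n}\Delta_k(y)\Big)\leq Cn^{-2/3}\,\Pi_n .$$
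This is the lower bound in (iii).

Next differentiate \eqref{eq:Delta} at $\rho$ and divide by $\Pi_{k+1}$. Since $|\varphi'(\rho)|\leq CN^{-4/3}$, the lower bound gives
$$w_n'(\rho)/\Pi_n=W_0'(\rho)+O\big((n/N)^{4/3}\big).$$
By Lemma~\ref{lem:cons} for the critical law, $W_0'(\rho)$ has a negative limit as $N\to\infty$. Thus $w_n'(\rho)\leq-c\,\Pi_n$ for $n\leq\theta N$, if $\theta$ is small. With convexity and \eqref{eq:lower}, this proves (ii). Letting $x\to0$ in \eqref{eq:slope} gives $-w_n'(\rho)\leq Cn^{-1/3}$, which proves the upper bound in (iii).

\emph{Step 4: complex $y$.} Let $x=|y-\rho|$ and $m_k=\Delta_k(y)/\Pi_k$. We have $m_0=W_0'(\rho)(y-\rho)+O(x^2)$. As long as $|m_k|\leq2|W_0'(\rho)|x$, the bounds (iii) and \eqref{eq:phi} turn \eqref{eq:Delta} into
$$|m_{k+1}-m_k|\leq C(k+1)^{-1/3}x^2+C(k+1)^{1/3}(x^3+N^{-4/3}x).$$
The sum over $k<n$ is at most $Cx\big(n^{2/3}x+n^{4/3}x^2+(n/N)^{4/3}\big)$. If $c$ and $\theta$ are small, the bound on $|m_k|$ therefore persists up to $k=n$, and (iv) follows.
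\end{proof}

\subsection{Subsequential limits}
Define
$$u^N(t)=N^2a_{\lfloor Nt\rfloor},\qquad h^N(t,s)=Nw_{\lfloor Nt\rfloor}(y_N(s)),\qquad\omega^N(t)=\sigma^{-1}|W_0'(\rho)|\,N^{1/3}\Pi_{\lfloor Nt\rfloor}.$$
By Helly's theorem we pass to a subsequence along which $u^N$ converges pointwise on $(0,\infty)$ to a non-increasing function $u$ with values in $[-\infty,\infty)$. Let $T'=\sup\{t:u(t)>-\infty\}\geq\theta$. By Proposition~\ref{prop:apriori} and Montel's theorem we may also assume that, for every rational $t<\theta$, the number $\omega^N(t)$ converges and $h^N(t,\cdot)$ converges uniformly on $\{|s|\leq ct^{-2/3}\}$.

From now on, until the end of Section~\ref{sec:solve}, a prime on a limiting function denotes $\partial_t$. By \eqref{eq:lambda}, the recursion \eqref{eq:w} is an Euler scheme of step $1/N$ for
\begin{equation}\label{eq:riccati}
h'=h^2+\lambda(s)+u(t).
\end{equation}
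The convergence $u^N\to u$ is bounded on compact subsets of $(0,T')$. For any $s\in\mathbb C$ we can start from a small rational time and apply Gronwall's lemma. We find that $h^N$ converges to an absolutely continuous solution $h(\cdot,s)$ of \eqref{eq:riccati} on $(0,t_*(s))$, where $t_*(s)$ is the minimum of its explosion time and $T'$. The convergence is locally uniform in $(t,s)$.

After decreasing $\theta$ we have $t_*(0)>\theta$. On $(0,\theta]$, the functions $\omega^N$ converge to a function $\omega$ with $\omega'=2h(\cdot,0)\,\omega$, and Proposition~\ref{prop:apriori} gives
\begin{gather}
|u(t)|\leq Ct^{-2},\qquad|h(t,0)|\leq Ct^{-1},\qquad c\leq t^{1/3}\omega(t)\leq C,\label{eq:limbounds}\\
h(t,s)-h(t,0)=-s\,\omega(t)\big(1+O(|s|t^{2/3}+t^{4/3})\big)\qquad\text{for }|s|\leq ct^{-2/3}.\label{eq:bc}
\end{gather}
The next lemma records what remains of the positivity of $e_n$ in the limit.

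\begin{lemma}\label{lem:pos}
\emph{(a)} If $s_1$ is real and $\Re s<s_1$, then $t_*(s)\geq t_*(s_1)$, and $|h'(t,s)|\leq h'(t,s_1)$ for almost every $t<t_*(s_1)$.

\emph{(b)} If $s$ is real and $t_*(s)<\infty$, then $h(t,s)\to+\infty$ as $t\uparrow t_*(s)$.
\end{lemma}
\begin{proof}
(a) For large $N$ we have $|y_N(s)|\leq y_N(s_1)$, hence $|e_n(y_N(s))|\leq e_n(y_N(s_1))$. By \eqref{eq:w}, the increments of $h^N(\cdot,s)$ are bounded in modulus by $1+o(1)$ times those of $h^N(\cdot,s_1)$. Both claims follow.

(b) The function $h(\cdot,s)$ is non-decreasing. If it is bounded near $t_*(s)$, then $t_*(s)=T'$. The functions $u^N$ are uniformly bounded from above on $[\theta,\infty)$, so each step increases $h^N(\cdot,s)$ by at most $((h^N)^2+C)/N$. Hence $h^N(\cdot,s)$ stays bounded up to a time $T'+\delta$, with $\delta>0$ independent of $N$. As $e_n\geq0$, \eqref{eq:w} gives $u^N\geq-(h^N)^2-C$ up to that time. This contradicts the definition of $T'$.
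\end{proof}

We now linearise \eqref{eq:riccati}. For $\lambda\in\mathbb C$ consider the equation
\begin{equation}\label{eq:schr}
\psi''=-(\lambda+u)\psi\qquad\text{on }(0,T').
\end{equation}
On $(0,\theta]$, the function $\omega^{-1/2}$ solves it for $\lambda=0$. Hence $\psi=\omega^{-1/2}f$ is a solution if and only if $(f'/\omega)'=-\lambda f/\omega$. Let $\xi(t)=\int_0^t\omega$. The solution with $f\to f_0$ and $f'/\omega\to f_1$ at $0$ is given by the Volterra equation
\begin{equation}\label{eq:volterra}
f(t)=f_0+f_1\xi(t)-\lambda\int_0^t\frac{\xi(t)-\xi(r)}{\omega(r)}\,f(r)\,\mathrm dr .
\end{equation}
Let $\chi(t,\lambda)$ and $\eta(t,\lambda)$ be the solutions of \eqref{eq:schr} corresponding to $(f_0,f_1)=(1,0)$ and $(0,1)$. They are entire in $\lambda$, real for real $\lambda$, and $\chi\eta'-\chi'\eta=1$. Iterating \eqref{eq:volterra} and using \eqref{eq:limbounds}, we get for $t\leq\theta$ and bounded $|\lambda|t^2$,
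\begin{equation}\label{eq:small}
\chi=\omega^{-1/2}\big(1+O(|\lambda|t^2)\big),\qquad\eta=\omega^{-1/2}\xi\,\big(1+O(|\lambda|t^2)\big),\qquad\eta'=O(t^{-1/6}).
\end{equation}
By \eqref{eq:bc}, the function $f(t)=\exp\big(-\int_0^t(h(r,s)-h(r,0))\,\mathrm dr\big)$ has $(f_0,f_1)=(1,s)$. Therefore
\begin{equation}\label{eq:psi}
h=-\frac{\psi'}{\psi},\qquad\text{where}\quad\psi(t,s)=\chi(t,\lambda(s))+s\,\eta(t,\lambda(s)).
\end{equation}
In particular $t_*(s)$ is the first zero of $\psi(\cdot,s)$, or $T'$ if there is none.

\section{Solving the Riccati equation}\label{sec:solve}
We keep the subsequential limit of the previous section and set
$$T_*=\sup_{s\in\mathbb R}t_*(s)\in(\theta,T'].$$
Our goal is to show that $T_*=T_\kappa$ and that $u=u_\kappa$ on $(0,T_*)$.

\subsection{Decay for large negative $s$}
For large $S$, let $\Sigma=\{s:|s|\geq S,\ |\arg(-s)|\leq2\pi/5\}$. On $\Sigma$ put $k=(-s)^{3/2}(1+\kappa/s^2)^{1/2}$, so that $k^2=-\lambda(s)$.

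\begin{lemma}\label{lem:decay}
Let $0<t_1<T_*$. There are $S,C$ such that, for $s\in\Sigma$,
$$|\psi(t_1,s)|\leq C\mathrm e^{-t_1\Re k}\qquad\text{and}\qquad|\eta(t_1,\lambda(s))|\leq C\mathrm e^{t_1|\Re k|}.$$
\end{lemma}
\begin{proof}
Choose a real $s_1$ with $t_*(s_1)>t_1$, and $S$ so large that $\Re s<\min(0,s_1)$ on $\Sigma$. We apply Lemma~\ref{lem:pos}(a) with the point $0$ for $t\leq\theta$, and with $s_1$ for $\theta\leq t\leq t_1$. With \eqref{eq:riccati} and \eqref{eq:limbounds}, this gives
$$|h(t,s)^2-k^2|\leq Ct^{-2}\qquad\text{for }0<t\leq t_1,\ s\in\Sigma .$$
Let $t_0=M/|k|$ with $M$ a large constant, and increase $S$ so that $t_0<\min(t_1,\theta)$. On the connected set $\{(t,s):s\in\Sigma,\ t_0\leq t\leq t_1\}$, the ratio $h/k$ stays close to one of the values $\pm1$. By Proposition~\ref{prop:apriori}(ii), $h\geq0$ when $t\leq\theta$ and $s$ is real and very negative, so this value is $+1$. Hence $|h-k|\leq C/(t^2|k|)$, and the integral of this bound over $[t_0,t_1]$ is at most $C/M$. By \eqref{eq:small}, $\psi(t_0,s)$ is bounded. The first estimate follows from $\psi(t_1,s)=\psi(t_0,s)\exp(-\int_{t_0}^{t_1}h)$.

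By \eqref{eq:small} again, $|\eta|+|\eta'/k|$ is bounded at $t_0$. Moreover
$$\eta(t)=\eta(t_0)\cosh k(t-t_0)+\eta'(t_0)\frac{\sinh k(t-t_0)}{k}-\int_{t_0}^t\frac{\sinh k(t-r)}{k}\,u(r)\eta(r)\,\mathrm dr .$$
Since $\int_{t_0}^{t_1}|u|\leq C|k|$, Gronwall's lemma gives the second estimate.
\end{proof}

\subsection{A polynomial identity}
A dot denotes $\partial_\lambda$. Let $d(\lambda)=27\lambda^2+4\kappa^3$, which up to sign is the discriminant of $s^3+\kappa s-\lambda$. Define the following entire function of $\lambda$:
$$P(t,\lambda)=d(\lambda)\,(\chi\dot\eta-\eta\dot\chi)-6\kappa\chi^2+9\lambda\chi\eta-4\kappa^2\eta^2 .$$
Its coefficients come from the identity $(3s^2+\kappa)(6\kappa s^2+9\lambda s+4\kappa^2)=d(\lambda)$, valid when $\lambda=s^3+\kappa s$. The next proposition is the analytic core of the paper.

\begin{proposition}\label{prop:poly}
For $0<t<T_*$ and $\lambda\in\mathbb C$ we have $P(t,\lambda)=\frac{27}{2}t\lambda+P(t,0)$.
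\end{proposition}
\begin{proof}
Let $s(\lambda)$ be a local inverse of $\lambda(s)$, and view $\psi=\chi+s\eta$ as a function of $\lambda$. Substitute $\chi=\psi-s\eta$ in $P$. Since $d(\lambda)\dot s=6\kappa s^2+9\lambda s+4\kappa^2$, the terms in $\eta^2$ cancel, and
\begin{equation}\label{eq:P}
P=d(\lambda)\,(\psi\dot\eta-\eta\dot\psi)-6\kappa\psi^2+(12\kappa s+9\lambda)\psi\eta .
\end{equation}
Fix $t$ and let $|\lambda_0|$ be large. Write $\lambda_0=-k_0^2$ with $\Re k_0\geq0$. On the disc $|\lambda-\lambda_0|\leq1$, choose the branch $s(\lambda)$ close to $-k_0^{2/3}$. It takes its values in $\Sigma$, and $|k-k_0|\leq1$. By Lemma~\ref{lem:decay} and Cauchy's estimate, at $\lambda_0$ we have
$$|\psi|+|\dot\psi|\leq C\mathrm e^{-t\Re k_0},\qquad|\eta|+|\dot\eta|\leq C\mathrm e^{t\Re k_0}.$$
Thus $P=O(|\lambda|^2)$ in the whole plane. By Liouville's theorem, $P=P_2(t)\lambda^2+P_1(t)\lambda+P_0(t)$. The coefficients are $C^1$ in $t$, and they tend to $0$ as $t\downarrow0$ by \eqref{eq:small}.

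Let $V=\lambda+u$ and $\mathcal LF=\frac12F'''+(VF)'+VF'$, in the sense of distributions. A direct computation shows that $\mathcal L$ annihilates the product of any two solutions of \eqref{eq:schr}. For $I=\chi\dot\eta-\eta\dot\chi$, we use $\dot\chi''=-V\dot\chi-\chi$ and $\dot\eta''=-V\dot\eta-\eta$ to get
$$\tfrac12I''+VI=\chi'\dot\eta'-\eta'\dot\chi',\qquad(\chi'\dot\eta'-\eta'\dot\chi')'=-VI'+\chi\eta'-\chi'\eta .$$
So $\mathcal LI=1$, and $\mathcal LP=27\lambda^2+4\kappa^3$. The coefficient of $\lambda^3$ gives $P_2'=0$, hence $P_2=0$. The coefficient of $\lambda^2$ then gives $2P_1'=27$.
\end{proof}

\subsection{Small times}
\begin{lemma}\label{lem:gamma}
As $t\downarrow0$ we have $\omega(t)=\gamma t^{-1/3}(1+O(t^{4/3}))$.
\end{lemma}
\begin{proof}
Differentiate $P$ in $\lambda$ at $\lambda=0$. By \eqref{eq:small} and Cauchy's estimate, each derivative in $\lambda$ gains a factor $t^2$. So Proposition~\ref{prop:poly} gives $\frac{27}2t=9\xi/\xi'+O(t^{7/3})$. Integrating $\xi'/\xi=\frac2{3t}(1+O(t^{4/3}))$ proves the claim with some constant $\tilde\gamma>0$ in place of $\gamma$.

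To identify $\tilde\gamma$, let $\epsilon>0$ and $f_\epsilon(t)=\omega(\epsilon t)^{1/2}\psi(\epsilon t,-\epsilon^{-2/3})$. By Proposition~\ref{prop:apriori}(ii), $h(r,s)\geq h(r,0)$ for $s<0$ and $r\leq\theta$. Hence $0<f_\epsilon\leq1$ on $(0,\theta/\epsilon]$. By \eqref{eq:volterra}, $f_\epsilon$ converges as $\epsilon\to0$ to the solution of
$$f(t)=1-\tfrac32\tilde\gamma t^{2/3}+\tfrac32\int_0^t(t^{2/3}-r^{2/3})\,r^{1/3}f(r)\,\mathrm dr .$$
In the variable $x=(3t/2)^{2/3}$, this function solves Airy's equation $\partial_x^2f=xf$. It is bounded on $[0,\infty)$, so $f=\Ai(x)/\Ai(0)$. We compare the coefficients of $t^{2/3}$ and use $\Ai'(0)/\Ai(0)=-3^{1/3}\Gamma(2/3)/\Gamma(1/3)$. This gives $\tilde\gamma=\gamma$.
\end{proof}

\subsection{The Painlev\'e equation}
\begin{proposition}[Identification of the limit]\label{prop:ident}
We have $T_*=T_\kappa$ and $u=u_\kappa$ on $(0,T_\kappa)$. If $\kappa\leq0$, then $T_\kappa=\infty$.
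\end{proposition}
\begin{proof}
Since $u$ is monotone and $u_\kappa$ is continuous, it is enough to identify them almost everywhere.

\emph{The case $\kappa=0$.} Here $g_0=\gamma t^{-1/3}$, $v_0=\frac2{3\gamma}t^{1/3}$ and $u_0=5/(36t^2)$. Proposition~\ref{prop:poly} gives $\chi\eta=\frac32t$ at $\lambda=0$, for all $t<T_*$. Together with $(\eta/\chi)'=\chi^{-2}$, this forces $\chi(t,0)$ to be proportional to $t^{1/6}$. Hence $u=u_0$ and $h(t,0)=-1/(6t)$ on $(0,T_*)$. By Lemma~\ref{lem:pos}(b), $T_*=\infty$.

\emph{The equations for $\kappa\neq0$.} Define the real function $v=-P(\cdot,0)/(9\kappa)$. Let $s$ be one of the two critical points $\pm s_0$ of the cubic, so that $s^2=-\kappa/3$. Then $\lambda(s)=\frac23\kappa s$ and $d(\lambda(s))=0$, and $P$ factorises as $-6\kappa\psi\tilde\psi$, with $\tilde\psi=\chi-2s\eta$. By Proposition~\ref{prop:poly},
\begin{equation}\label{eq:factor}
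\psi\tilde\psi=\tfrac32(v-ts),\qquad\text{while}\qquad\psi\tilde\psi'-\psi'\tilde\psi=-3s .
\end{equation}

We check that $\psi(\cdot,\pm s_0)$ has no zero in $(0,T_*)$. For $\kappa>0$ this follows from \eqref{eq:factor}, because $s_0$ is not real. For $\kappa<0$, take $s_0>0$. By \eqref{eq:lambda}, $J^N$ has a real zero $y_N(s^N)$ with $s^N\to s_0$. Lemma~\ref{lem:cons} gives $h^N(t,s^N)<0$ for all $t$, so $h(\cdot,s_0)\leq0$. By Lemma~\ref{lem:pos}, $t_*(\pm s_0)=\infty$. In particular $T_*=\infty$ in this case.

We may thus define real functions $b$ and $g$ on $(0,T_*)$ by $h(t,\pm s_0)=b(t)\mp s_0g(t)$. From \eqref{eq:factor} we get $2\psi'\tilde\psi=\frac32(v'+s)$, that is,
$$2(b-sg)(v-ts)=-v'-s\qquad\text{for }s=\pm s_0 .$$
Separating the odd and even parts in $s$, both here and in \eqref{eq:riccati}, gives
$$2tb+2gv=1,\qquad v'=-2bv+\tfrac23\kappa tg,\qquad g'=2bg-\tfrac23\kappa,\qquad u=b'-b^2+\tfrac13\kappa g^2 .$$
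Eliminating $b$ yields exactly \eqref{eq:P3} and \eqref{eq:u}. As $t\downarrow0$, we have $g\sim\omega$ by \eqref{eq:bc}, and $v\sim\frac23\chi(t,0)^2=\frac23\omega^{-1}$ by \eqref{eq:small}. So \eqref{eq:init} holds, by Lemma~\ref{lem:gamma}. By uniqueness, $T_*\leq T_\kappa$ and $u=u_\kappa$ on $(0,T_*)$. This finishes the case $\kappa<0$.

\emph{The lifetime for $\kappa>0$.} Suppose that $T_*<T_\kappa$. Then $u$ and $v$ are bounded on $[\theta,T_*)$, and $\chi,\eta$ extend to $t=T_*$ as solutions of \eqref{eq:schr}. Let $s<0$ be such that $t:=t_*(s)<T_*$. Then $t>\theta$, $\psi(t,s)=0$ and $\psi'(t,s)<0$. The relation $\psi\eta'-\psi'\eta=1$ gives $\eta>0$ at this point. By Lemma~\ref{lem:pos}(a), $\psi(t,\tilde s)\geq0$ for $\tilde s<s$. As the cubic is increasing, $\dot\psi\leq0$. Now \eqref{eq:P} gives $P(t,\lambda(s))\geq0$, that is,
$$\tfrac32t\lambda(s)\geq\kappa v(t).$$
This is impossible when $s$ is negative enough. So $t_*(s)=T_*$ for all such $s$, and Lemma~\ref{lem:pos}(b) forces $\psi(T_*,s)=0$. The entire function $\psi(T_*,\cdot)$ then vanishes identically. Taking two distinct values of $s$ with the same $\lambda$ gives $\chi(T_*,\lambda)=\eta(T_*,\lambda)=0$, which contradicts $\chi\eta'-\chi'\eta=1$.
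\end{proof}

\section{Probabilistic consequences}

\subsection{Theorem \ref{thm:window}: the critical window}\label{sec:thm1}
Assume first \eqref{eq:H}. By Proposition~\ref{prop:ident}, every subsequential limit of $u^N$ equals $u_\kappa$ on $(0,T_\kappa)$. So the whole sequence converges, and the convergence is locally uniform because the $u^N$ are monotone. By \eqref{eq:small} and Lemma~\ref{lem:gamma}, the function \eqref{eq:psi} is $\gamma^{-1/2}$ times the function $\psi$ of the statement. The latter is determined by its expansion at $0$, since a non-zero solution of \eqref{eq:schr} is of order $t^{1/6}$ or $t^{5/6}$ there. This proves the second convergence.

It remains to remove \eqref{eq:H}. Let $n_*=\sup\{n:w_n(\rho)\leq0\}$. For fixed $n$, the number $w_n(\rho)$ converges as $N\to\infty$ to its value for the critical law, which is negative by Lemma~\ref{lem:cons}. Hence $n_*\to\infty$. Suppose that $n_*/N\to0$ along a subsequence. If we use $n_*$ in place of $N$ as the time scale, then \eqref{eq:window} holds with $\kappa=0$, and so does \eqref{eq:H}. What we have just proved gives $n_*w_{2n_*}(\rho)\to-\frac1{12}$. This contradicts the definition of $n_*$.

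Therefore $n_*\geq cN$ for some $c>0$, and \eqref{eq:H} holds with $cN$ in place of $N$. By the scaling relations of Lemma~\ref{lem:ode}, the statement of the theorem is invariant under this replacement. \qed

\subsection{Theorem \ref{thm:DR}: the change of variable}\label{sec:DR}
Let $H(y)=\E[y^Z]$ and $W=HG/y$. The law of $Z$ is a fixed point of \eqref{eq:rde}, so $W-W^2=p_\circ\phi$. We have $p_\circ>0$, since otherwise $W\equiv1$ and $A\leq1$. By \eqref{eq:mean}, the walk has drift $-p_\circ$. Its steps are at least $-1$, so $\E[\tau(1)]=1/p_\circ$ and $\E[z^{\tau(k)}]=Y(z)^k$, where $Y=zH(Y)G(Y)$. Thus for $0<z\leq1$,
\begin{equation}\label{eq:conj}
W(Y(z))=\frac1z,\qquad\text{and hence}\qquad p_\circ\,\phi(Y(z))=\frac{z-1}{z^2}.
\end{equation}
The right-hand side is the function $\phi$ of the model with no arrivals.

Let $\widetilde H_n,\widetilde W_n,\tilde q_n$ be associated with $\widetilde Z_n$, and put
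$$f_n(z)=z\widetilde W_n(Y(z))=\frac{\widetilde H_n(Y(z))}{H(Y(z))} .$$
We have $f_n(0)^2=\tilde q_n/p_\circ$. Evaluating \eqref{eq:W} at $Y(z)$ and using \eqref{eq:conj} gives
$$f_{n+1}(z)=\frac{f_n(z)^2}{z}+\Big(1-\frac1z\Big)f_n(0)^2 .$$
This is the recursion satisfied by $\E[z^{D_n}]$, and $f_0(z)=\E[Y(z)^B]=\E[z^{D_0}]$. Therefore $\widetilde H_n(Y(z))=H(Y(z))\,\E[z^{D_n}]$, which is the identity in law. The two consequences follow by setting $z=0$ and by taking means. \qed

\begin{remark}
Let $\mu$ be generic critical. Lemma~\ref{lem:cons} gives $2H(\rho)G(\rho)\leq\rho$. Since $Y(2)$ is the smallest non-negative solution of $Y=2H(Y)G(Y)$, we get $Y(2)\leq\rho$. So \eqref{eq:conj} holds up to $z=2$, with $p_\circ=1/(4\phi(\rho))$. It gives $Y(2)=\rho$ and $\rho-Y(z)\asymp(2-z)^{2/3}$, whence $\E[\tau(1)2^{\tau(1)}]=\infty$. This proves the claim made after Theorem~\ref{thm:DR}.
\end{remark}

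\subsection{Theorem \ref{thm:free}: the growth rate}\label{sec:free}
We have $J_\alpha(\rho)=\E[\rho^A(A(\rho-1)-\rho+2)]$. As a function of the integer $A$, the expression inside the expectation has increments at least $2(\rho-1)$. Stochastic monotonicity then gives $\partial_\alpha J_\alpha(\rho)\geq2(\rho-1)$, so $\Lambda>0$. With $N=(\alpha-\alpha_c)^{-3/4}$, condition \eqref{eq:window} holds for $\kappa=\Lambda$, and $T_\Lambda=\Lambda^{-3/4}T_1$. It is thus enough to prove that under \eqref{eq:window}, with $\kappa>0$,
\begin{equation}\label{eq:goal}
N^{-1}\log\mathcal F(\mu^N)\to-T_\kappa\log2 .
\end{equation}
As in Section~\ref{sec:thm1} we may assume \eqref{eq:H}. Let $n_0=\lfloor\theta N/2\rfloor$, and write $H_*,W_*,q_*,e_*$ for the quantities of index $n_0$. By Proposition~\ref{prop:apriori} and \eqref{eq:w},
\begin{equation}\label{eq:star}
W_*'(1)=\E[Z_{n_0}]+\E[A]-1<0,\qquad W_*(\rho)\leq\tfrac12,\qquad e_*(\rho)\leq CN^{-2},\qquad q_*\to p_\circ .
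\end{equation}

\paragraph{Upper bound.} Let $t\in(\theta,T_\kappa)$ and $n=\lfloor Nt\rfloor$. Subtracting \eqref{eq:mean} at $n_0$ from \eqref{eq:mean} at $n$ gives
$$\E[Z_n]-\E[Z_{n_0}]=q_*-q_n+e_n(1)-e_*(1).$$
By Theorem~\ref{thm:window}, $N^2(q_*-q_n)\to4p_\circ(u_\kappa(\theta/2)-u_\kappa(t))$. Since $T_*=T_\kappa$, there is a real $s$ with $t_*(s)>t$, and then $0\leq e_n(1)\leq e_n(y_N(s))=O(N^{-2})$. Recalling that $u_\kappa\to-\infty$ at $T_\kappa$, we obtain
\begin{equation}\label{eq:excess}
\limsup_{N\to\infty}N^2\big(\E[Z_{\lfloor Nt\rfloor}]-\E[Z_{n_0}]\big)<\infty,\qquad\lim_{t\uparrow T_\kappa}\,\liminf_{N\to\infty}N^2\big(\E[Z_{\lfloor Nt\rfloor}]-\E[Z_{n_0}]\big)=\infty .
\end{equation}
In particular $\E[Z_n]\leq2$, and \eqref{eq:Fbounds} gives the upper bound in \eqref{eq:goal}.

\paragraph{Derrida--Retaux coordinates.} There is no stationary flux above the threshold, so we use $Z_{n_0}$ in its place. Let $Y(z)$ be the generating function of the hitting time of $-1$ by the walk with steps $Z_{n_0}+A-1$. Then $W_*(Y(z))=1/z$. By \eqref{eq:star} we have $Y(1)=1$ and, as in the remark above, $Y(2)\leq\rho$. For $n\geq n_0$ put
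$$U_n(z)=\sum_{k=n_0}^{n-1}e_k(Y(z)),\qquad Q_n(z)=\frac{U_n(z)^2}{q_*-e_*(Y(z))} .$$
These are power series with non-negative coefficients and no constant term, and they converge at $z=1$. The coefficients of $U_n$ are non-decreasing in $n$, and $U_n(1)=\E[Z_n]-\E[Z_{n_0}]$.

At the point $Y(z)$ we have $W_n=W_*+\phi\,U_n$ and $\phi\cdot(q_*-e_*)=W_*-W_*^2=(z-1)/z^2$. So \eqref{eq:W} becomes
\begin{equation}\label{eq:U}
U_{n+1}=\frac2z\,U_n+\frac{z-1}{z^2}\,Q_n+e_*(Y(z))+q_n-q_* .
\end{equation}
For $j\geq1$ define
$$r_n(j)=2^j[z^j]U_n,\qquad R_n(j)=2^j\sum_{i\geq j}[z^i]U_n,\qquad M_n(a,b)=\sum_{a<j\leq b}r_n(j).$$
All three are non-negative and non-decreasing in $n$, and $R_n(1)=2(\E[Z_n]-\E[Z_{n_0}])$. Since $r_n(j)=R_n(j)-\frac12R_n(j+1)$,
\begin{equation}\label{eq:MR}
M_n(a,b)\geq\frac12\sum_{a<j\leq b}R_n(j)-\frac12R_n(b+1).
\end{equation}
Summing the coefficients of order at least $j$ in \eqref{eq:U}, we find
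\begin{equation}\label{eq:R}
R_{n+1}(j)=R_n(j+1)+2^j[z^{j+1}]Q_n+\beta(j),
\end{equation}
where $\beta(j)\geq0$ and $\sum_j\beta(j)\leq2e_*(Y(2))\leq CN^{-2}$.

\begin{lemma}\label{lem:three}
There is $C_2$ such that, for all $n\geq n_0$ and all integers $m\geq0$, $j\geq1$:
\begin{enumerate}
\item[(a)] $R_{n+m}(j)\geq R_n(j+m)$;
\item[(b)] $R_{n+2b}(j)\geq\frac12M_n(0,b)\,M_n(a,b)$ whenever $j\leq a<b$;
\item[(c)] $R_n(j)\geq R_n(1)-C_2\big(M_n(0,j)^2+N^{-2}\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $q_*\leq1$, we have $2^i[z^i]Q_n\geq(r_n*r_n)(i)$. Iterating \eqref{eq:R} and using monotonicity in $n$ gives
$$R_{n+m}(j)\geq R_n(j+m)+\frac12\sum_{j<i\leq j+m}(r_n*r_n)(i).$$
This implies (a). It also implies (b), because every sum of an element of $(0,b]$ and an element of $(a,b]$ lies in $(j,j+2b]$. For (c), insert $R_{n+1}(i)\geq R_n(i)$ in \eqref{eq:R} and sum over $1\leq i<j$. We conclude using $\sum_{i\leq j}2^i[z^i]Q_n\leq M_n(0,j)^2/(q_*-e_*(\rho))$ and \eqref{eq:star}.
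\end{proof}

For $\ell$ a power of $2$, let $\mathcal J(n,\ell)$ be the property
$$R_n(j)\geq\frac{512}{\ell^2}\qquad\text{for all }1\leq j\leq\ell .$$
The next lemma shows that it leads to a jam within $4\ell$ steps.

\begin{lemma}[Halving the scale]\label{lem:halve}
If $\ell\geq16$, then $\mathcal J(n,\ell)$ implies $\mathcal J(n+2\ell,\ell/2)$. Consequently it implies $\E[Z_{n+4\ell}]\geq4$.
\end{lemma}
\begin{proof}
Let $j\leq\ell/2$. If $R_n(\ell+1)\geq128/\ell$, then Lemma~\ref{lem:three}(a) and monotonicity give $R_{n+2\ell}(j)\geq128/\ell\geq2048/\ell^2$. Otherwise \eqref{eq:MR} gives $M_n(\ell/2,\ell)\geq64/\ell$, and Lemma~\ref{lem:three}(b) gives $R_{n+2\ell}(j)\geq2048/\ell^2$ again. This is $\mathcal J(n+2\ell,\ell/2)$. By iteration $\mathcal J(n+4\ell,8)$ holds, so $R_{n+4\ell}(1)\geq8$.
\end{proof}

\paragraph{Lower bound.} Fix $\delta\in(0,1)$. We show that $\mathcal J(n,\ell)$ holds for some $n\leq(T_\kappa+2\delta)N$ and $16\leq\ell\leq\delta N/2$. All estimates are for $N$ large.

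By \eqref{eq:excess}, there is $t_1\in(\theta,T_\kappa)$ such that $R_{n_1}(1)\geq(2C_2+1)N^{-2}$ for $n_1=\lfloor Nt_1\rfloor$. By Lemma~\ref{lem:three}(a) and the first part of \eqref{eq:excess}, there is $C_3$ such that
$$r_{n_1}(j)\leq R_{n_1}(j)\leq C_3N^{-2}\qquad\text{for }j\leq\tfrac12(T_\kappa-t_1)N .$$
Let $\delta_1=\min(\delta,1/C_3,(T_\kappa-t_1)/3)$ and $L=2\lfloor\delta_1N/2\rfloor$. Then $M_{n_1}(0,L)\leq1/N$, so Lemma~\ref{lem:three}(c) gives $R_{n_1}(j)\geq N^{-2}$ for $j\leq L$. By \eqref{eq:MR},
\begin{equation}\label{eq:seed}
M_{n_1}(L/2,L)\geq\frac{\delta_1}{5N}.
\end{equation}

Now let $\Theta$ be a large constant. By \eqref{eq:excess}, there is $t_2\in(t_1,T_\kappa)$ such that $R_{n_2}(1)\geq(\Theta+C_2\Theta^2+C_2)N^{-2}$ for $n_2=\lfloor Nt_2\rfloor$. If $M_{n_2}(0,L)\leq\Theta/N$, then Lemma~\ref{lem:three}(c) gives $R_{n_2}(j)\geq\Theta N^{-2}$ for $j\leq L$. Otherwise we apply Lemma~\ref{lem:three}(b) together with \eqref{eq:seed}. In both cases,
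$$R_{n_2+2L}(j)\geq\frac{\Theta\delta_1}{10N^2}\qquad\text{for }j\leq L/2 .$$
Let $\ell$ be the power of $2$ in $(L/4,L/2]$, so that $\ell\geq\delta_1N/5$. If $\Theta\delta_1^3\geq250\cdot512$, then $\mathcal J(n_2+2L,\ell)$ holds, as required.

By Lemma~\ref{lem:halve} and \eqref{eq:Fbounds}, $\mathcal F(\mu^N)\geq2^{-(T_\kappa+4\delta)N}$. Since $\delta$ is arbitrary, \eqref{eq:goal} follows. \qed

\subsection{Examples}
The values of $\alpha_c$ and $\rho$ below are those of \cite{ACCH}. The rest is direct substitution.

\paragraph{Binary$_{0/2}$ arrivals.} Here $G_\alpha(y)=1-\frac\alpha2+\frac\alpha2y^2$ and $\rho=3$. We find $J_\alpha(3)=14\alpha-1$, $p_\circ=\frac78$ and $\sigma^3=\frac1{288}$. So $\Lambda=\frac{49}{108}288^{1/3}\approx2.996$.

\paragraph{Poisson arrivals.} Here $G_\alpha(y)=\mathrm e^{\alpha(y-1)}$ and $\rho=2+\sqrt2$. We find $p_\circ\partial_\alpha J_\alpha(\rho)=\rho^3/4$ and $\sigma^{-1}=\rho\,(6+6\sqrt2)^{1/3}$. So $\Lambda=1/(4\sigma)$.

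\paragraph{Geometric arrivals.} Here $G_\alpha(y)=1/(1+\alpha-\alpha y)$ and $\rho=3$. We find $\partial_\alpha J_\alpha(3)=\frac{128}9$, $p_\circ=\frac{27}{32}$ and $\sigma=\frac16$. So $\Lambda=\frac83$.

\section{Extensions and comments}\label{sec:comments}
Nothing in this section is used in the proofs.

\subsection{Two comparisons}
For $\kappa<0$, put $g_\kappa=(|\kappa|/3)^{1/4}\mathrm e^{\Psi}$ and $r=4(|\kappa|/3)^{3/4}t$. Then \eqref{eq:P3bis} and \eqref{eq:init} become
$$\partial_r^2\Psi+\frac1r\partial_r\Psi=\frac12\sinh2\Psi,\qquad\mathrm e^{-\Psi}\sim\frac{\Gamma(1/3)}{2\Gamma(2/3)}\,r^{1/3}\quad\text{as }r\downarrow0 .$$
McCoy, Tracy \& Wu \cite{MTW} showed that the solution with exponent $\nu$ at $0$ which decays at infinity has amplitude $2^{-3\nu}\Gamma(\frac{1-\nu}2)/\Gamma(\frac{1+\nu}2)$. For $\nu=\frac13$ this is exactly our constant, which we obtained in a different way in Lemma~\ref{lem:gamma}. The same solution appears in the work of Cecotti \& Vafa \cite{CV} on a cubic superpotential.

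On the supercritical side, Bahl, Barnet \& Junge \cite{BBJ} certified by a computation over $50$ generations that binary arrivals with $\alpha=0.08698$ are supercritical. For this value, our asymptotic jamming time $T_1(\Lambda(\alpha-\alpha_c))^{-3/4}$ is about $49$.

\subsection{Non-generic arrival laws}
Our results require $\rho$ to lie inside the disc of convergence of $G$. If it lies on the boundary and $\phi(\rho)-\phi(y)\asymp(\rho-y)^\beta$ with $2<\beta<3$, the balance of terms in the Riccati equation suggests that $3/4$ is replaced by $\beta/(2\beta-2)$. We have not proved this. Proposition~\ref{prop:poly} uses that $\lambda(s)$ is a polynomial, so we do not expect a Painlev\'e equation in that case.

\subsection{Other trees}
On $d$-ary and supercritical Galton--Watson trees, the square in \eqref{eq:W} is replaced by another convex function, which is still quadratic to leading order near the critical point. We therefore conjecture that the same functions $u_\kappa$ describe the generic critical window on those trees. Section~\ref{sec:solve} uses only properties of the limiting equation. The parts that would need new work are Proposition~\ref{prop:apriori} and the lower bound of Section~\ref{sec:free}.

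\end{document}
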